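\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,enumitem,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mypar}[1]{\medskip\noindent{\bfseries #1.}~}

\title{W-Streaming Edge Coloring Near Vizing's Bound in Optimal Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every simple graph of maximum degree $\Delta$ can be edge-colored with $\Delta+1$ colors. We ask how close to this bound one can get in the W-streaming model, where the edges are read once, in adversarial order, and most colors must be announced long before the stream ends. Earlier sublinear-space algorithms for this setting lose at least a constant factor in the number of colors. We give a randomized polynomial-time algorithm that colors any $n$-vertex simple graph with $\Delta+k$ colors in $\tO(n\Delta/k)$ bits of space, for every $1\le k\le\Delta^{1/10}$. In particular, $\Delta+\mathrm{polylog}(n)$ colors are achievable in sublinear space. This is fewer colors than any online algorithm can guarantee, even with unlimited memory. A short lower bound shows that the space is optimal up to polylogarithmic factors. The algorithm colors expanders extracted from the stream without wasting colors, and repairs the imbalance they leave behind using a random reserve of colors and edges.
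\end{abstract}

\section{Introduction}

An edge coloring is proper if edges with a common endpoint get different colors. A simple graph of maximum degree $\Delta$ needs at least $\Delta$ colors, and Vizing \cite{Vizing} proved that one more is always enough. In scheduling applications the colors are time slots, so each color beyond $\Delta$ is a slot lost to the algorithm.

For graphs too large to store, the problem is studied in the W-streaming model \cite{DFR}. The algorithm reads the edges one at a time and writes their colors to an output stream that it cannot read back. Ghosh and Stoeckl \cite{GS} and, independently, Saneian and Behnezhad \cite{SB} showed that $O(\Delta)$ colors can be achieved in $\tO(n\sqrt\Delta)$ space. Later work reduced the number of colors needed in near-linear space \cite{CMZ,CCZ}. All of these algorithms save memory by discarding colors that were never used, and so stay a constant factor or more away from Vizing's bound.

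There is a further obstacle to getting very close to $\Delta$. An algorithm that colors each edge on arrival needs $\Delta+\Omega(\sqrt\Delta)$ colors, however much memory it has \cite{CPW}. To do better, a streaming algorithm must hold back a few edges and use them to repair the effects of all the decisions it has already made final. We show that this is possible, and that holding back about a $1/k$ fraction of the edges brings the excess down to $k$ colors.

\subsection{Our Results and Contributions}

Table~\ref{tab} compares our bounds with earlier ones.

\begin{table}[h]
\centering
\begin{tabular}{lllll}
\toprule
Bound & Edge order & Colors & Space & Reference\\
\midrule
Upper & Random & $(1+o(1))\Delta$ & $\tO(n)$ & \cite{CL}\\
Upper & Adversarial & $\tO(\Delta^{4/3+\eta})$, fixed $\eta>0$ & $\tO(n)$ & \cite{CCZ}\\
Upper & Adversarial & $O(\Delta)$ & $\tO(n\sqrt\Delta)$ & \cite{GS,SB}\\
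Upper & Adversarial & $\Delta+k$, for $k\le\Delta^{1/10}$ & $\tO(n\Delta/k)$ & Theorem~\ref{thm:ub}\\[1mm]
Lower & Adversarial & $2\Delta-1$ & $\Omega(n)$ & \cite{CMNS}\\
Lower & Adversarial & $\Delta+k$, for $k\le\sqrt\Delta/1500$ & $\Omega(n\Delta/k)$ & Theorem~\ref{thm:lb}\\
\bottomrule
\end{tabular}
\caption{One-pass W-streaming edge coloring of simple graphs.}\label{tab}
\end{table}

\mypar{The algorithm} Our main result is the following.

\begin{theorem}[Formalized in Theorem~\ref{thm:ub-formal}]\label{thm:ub}
For every $1\le k\le\Delta^{1/10}$, there is a randomized one-pass W-streaming algorithm that edge-colors any simple graph, presented in adversarial order, with $\Delta+k$ colors using $\tO(n\Delta/k)$ bits of space.
\end{theorem}

For example, $\Delta+\Delta^{0.1}$ colors take $\tO(n\Delta^{0.9})$ bits. If $\Delta\ge\log^{60}n$, then $\Delta+\log^6n$ colors take $O(n\Delta/\log^3n)$ bits. The algorithm runs in polynomial time and needs no random oracle.

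\mypar{Optimality} We complement the algorithm with a matching bound.

\begin{theorem}[Formalized in Theorem~\ref{thm:lb-formal}]\label{thm:lb}
For $n\ge4\Delta$ and $1\le k\le\sqrt\Delta/1500$, every randomized one-pass W-streaming algorithm that uses $\Delta+k$ colors needs $\Omega(n\Delta/k)$ bits, even on bipartite graphs.
\end{theorem}

\begin{corollary}
For sufficiently large $\Delta$, $n\ge4\Delta$ and $1\le k\le\Delta^{1/10}$, the one-pass space complexity of $(\Delta+k)$-edge-coloring is $n\Delta/k$, up to polylogarithmic factors.
\end{corollary}

The algorithm is for simple graphs and streams that are fixed in advance. We do not know the right space bound for $\Delta^{1/10}<k<\sqrt\Delta$.

\mypar{Techniques} We split almost all the colors into $\tO(k^2)$ \emph{palettes} of $b$ colors each. Every vertex spends the palettes in its own random order. Whenever the buffer of uncolored edges becomes dense, we extract a bipartite expander from it. Expansion lets us split most of this graph into exactly $b$-regular subgraphs, one per palette. A vertex that spends a palette therefore uses every color in it.

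Each vertex keeps an $\tO(1/k)$ fraction of the palettes in reserve, and we store a similar fraction of the edges. When the stream ends, we use the stored edges to fill each reserved palette at each vertex to within $O(\log n)$ of its size. This wastes only $\tO(k)$ colors per vertex.

The difficulty is that the graph may have sparse cuts, across which the earlier decisions are unbalanced. Lemma~\ref{lem:noise} uses an electrical flow to show that the imbalance could be routed through the whole graph with low congestion. Lemma~\ref{lem:sampling} transfers any such routing to the few vertices and edges that are still available.

\subsection{Related Work}

\mypar{Online model} Greedy coloring uses $2\Delta-1$ colors, which is optimal for small degrees \cite{BMN}. Without a memory limit, $(1+o(1))\Delta$ colors suffice when $\Delta=\omega(\log n)$ \cite{BSVW}. The $\Delta+\Omega(\sqrt\Delta)$ lower bound of \cite{CPW} rests on random fluctuations of square-root size, and so does Theorem~\ref{thm:lb}.

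\mypar{W-streaming and communication} Streaming edge coloring was introduced in \cite{BDHKS} and developed in \cite{CL,ASZ,GS,SB,CMZ,CCZ}. Ghosh and Stoeckl \cite{GS} proved a space lower bound for deterministic online algorithms, and Chang, Mishra, Nguyen and Salim \cite{CMNS} proved an $\Omega(n)$ bound for W-streaming. The latter work studies two-party protocols, for which $(1+\eps)\Delta$ colors were recently achieved with $O(n)$ communication \cite{CDN}.

\mypar{Ideas taken from earlier work} Giving each vertex a random ordering that it consumes block by block comes from \cite{GS}; random shifts play this role in \cite{SB}. Tracking whole palettes instead of single colors is used in \cite{CMZ,CCZ}. Setting aside a random reserve in order to finish an approximate solution is the absorption method \cite{RRS}. We also use standard expander decomposition \cite{KVV}, and our sampling lemma builds on spectral sparsification \cite{SS}.

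\section{Preliminaries}

\subsection{Notation}

Logarithms are in base $2$, and $\tO$ hides factors polylogarithmic in $n$. An event holds \emph{w.h.p.} if it fails with probability $O(n^{-10})$. Our analysis involves $O(n^4)$ such events, and we take a union bound over all of them.

For a real function $f$ on vertices, an edge set $T$, and a weighting $y$ of edges, define
\[
\nabla f(uv)=f(u)+f(v),\qquad \cE_T(f)=\sum_{e\in T}|\nabla f(e)|,\qquad \partial y(v)=\sum_{e\ni v}y(e).
\]
Note the plus sign in $\nabla$. We call $\partial y(v)$ the \emph{load} of $v$. We have $\ip{\partial y}{f}=\sum_e y(e)\nabla f(e)$.

\subsection{Basic Definitions}

Let $P$ be a bipartite graph with degrees $d_P(v)$, and let $s$ equal $+1$ on one side and $-1$ on the other. A vector $\beta$ is \emph{balanced} if $\ip{\beta}{s}=0$. The load vector of any weighting of $P$ is balanced. The \emph{volume} of a vertex set is its total degree. A graph is a \emph{$\phi$-expander} if every cut has at least $\phi$ times as many edges as the smaller of the volumes of its two sides.

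\begin{fact}[Duality]\label{f:dual}
Let $T$ be a graph on $Z$, let $\beta\in\RR^Z$, and let $\alpha,\lambda\ge0$. There is a weighting $y$ of $T$ with $\|y\|_\infty\le\alpha$ and $\|\beta-\partial y\|_\infty\le\lambda$ if and only if $\ip{\beta}{f}\le\alpha\cE_T(f)+\lambda\|f\|_1$ for all $f\in\RR^Z$.
\end{fact}

Indeed, the right-hand side is the support function of the compact convex set of all such $\beta$.

\begin{fact}[Expansion]\label{f:exp}
If $P$ is a bipartite $\phi$-expander, then for each $f$ there is a $\tau\in\RR$ with $\phi\sum_v d_P(v)|f(v)-\tau s(v)|\le\cE_P(f)$. Hence a balanced $\beta$ with $|\beta(v)|\le\alpha\phi\,d_P(v)$ for all $v$ satisfies $\ip{\beta}{f}\le\alpha\cE_P(f)$.
\end{fact}

To see this, let $\tau$ be a degree-weighted median of $s(v)f(v)$ and integrate over the level sets of this function.

\begin{fact}[Integrality of flows]\label{f:int}
For every $[0,1]$-weighting of a bipartite graph, there is a subgraph in which each degree is the floor or the ceiling of the corresponding load.
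\end{fact}

\begin{fact}[K\H{o}nig; Vizing \cite{Vizing}; Fournier \cite{Fournier}]\label{f:col}
A simple graph with degrees at most $b$ can be edge-colored with $b+1$ colors. If it is bipartite, or if its vertices of degree $b$ form an independent set, then $b$ colors suffice.
\end{fact}

\subsection{Models}

The algorithm is given $n$, $k$, and a bound $\Delta$ on the degrees of a simple graph $G$. It reads the edges once, in an order that does not depend on its random bits. It \emph{succeeds} if it prints each edge of $G$ exactly once, prints nothing else, and assigns colors from $[\Delta+k]$ that form a proper coloring. It may print at any time, including after the stream ends. All working memory counts toward its space.

\section{Edge coloring on edge arrival streams}

We first reduce to regular graphs.

\begin{lemma}\label{lem:regular}
Using $O(n\log n)$ bits, one can append edges to the stream so that the result is a simple $\Delta$-regular graph on $2n$ vertices.
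\end{lemma}

\begin{proof}
We may assume $\Delta<n$. Add $n$ new vertices. Join each old vertex $v$ to $\Delta-\deg(v)$ new vertices, going through the new vertices cyclically. The degrees still needed by the new vertices lie in $[0,n-1]$, differ by at most one, and have an even sum. Some simple graph has these degrees: among graphs with the right number of edges, take one minimizing the sum of the squared degrees. The Havel--Hakimi procedure lists the edges of such a graph while storing only the remaining degrees.
\end{proof}

From now on $G$ is $\Delta$-regular and $n$ is its number of vertices. The appended edges are processed like the others, but their colors are not printed.

\mypar{Parameters} Let $\ell=\log n$ and suppose $\ell^6/2\le k\le\Delta^{1/10}$. Let $C$ be a large absolute constant. Until the proof of Theorem~\ref{thm:ub-formal}, constants hidden in $O(\cdot)$ do not depend on $C$, and $n$ is large in terms of $C$. Let $\phi=\Theta(\ell^{-2})$ be the value from Lemma~\ref{lem:piece}, and set
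\begin{gather*}
\eps=C^2\ell^2/k,\qquad B=\lceil C\ell/\eps^2\rceil,\qquad a=\lceil(1+\eps/2)\Delta/B\rceil,\qquad b=\lfloor(1-3\eps)a\rfloor,\\
r_0=\lceil\eps B/4\rceil,\qquad w=r_0a,\qquad \delta=\eps^4/\ell^4,\qquad L=\lceil200\ell\rceil,\\
\theta=b/a,\qquad \theta'=\theta/(1-\eps),\qquad \gamma=Bb/\Delta-\theta.
\end{gather*}
There are $B$ disjoint palettes of $b$ colors each. Since $\eps=o(1)$ and $\Delta\ge k^{10}\ge\ell^{20}/\eps^{10}$, we have
\begin{gather}
a\ge\ell^{18}/\eps^8,\qquad (1-o(1))a=b\le\Delta/B,\qquad r_0\ge\phi^{-2},\qquad r_0^2/B\ge C\ell/16,\label{eq:p1}\\
\theta'=1-(2+o(1))\eps,\qquad \gamma=(1/2+o(1))\eps,\label{eq:p2}\\
\sqrt{b\ell}+\delta Ba=o(\eps^2\phi a),\qquad \delta+\sqrt{\ell/b}=o(\phi\eps/B).\label{eq:p3}
\end{gather}

\mypar{Windows and reserves} Each vertex $v$ draws a uniformly random ordering $\sigma_v$ of the palettes. The first $r_0$ palettes form its \emph{core} $Z_0(v)$. From time to time the algorithm forms a \emph{group} of $ra$ edges at $v$, for some integer $r\ge r_0$. The group receives the next $r$ palettes of $\sigma_v$ as its \emph{window}. Groups at $v$ are disjoint, so they take at most $\Delta/a\le B-r_0$ palettes in total.

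The palettes that end up in no window of $v$ form its \emph{reserve} $Z(v)\supseteq Z_0(v)$. An edge in no group at $v$ is \emph{loose} at $v$. The algorithm will ensure that the number $o_v$ of loose edges at $v$ is at most $33w$. From $|Z(v)|=B-(\Delta-o_v)/a$ we get
\begin{equation}\label{eq:reserve}
b\,|Z(v)|=\gamma\Delta+\theta o_v,\qquad \eps B/4\le|Z(v)|\le9\eps B.
\end{equation}
For an edge $e$ at $v$, let $S(v,e)$ be the window of its group at $v$, or $Z(v)$ if $e$ is loose at $v$.

\mypar{Labels} Each edge $e=uv$ is independently \emph{flexible} with probability $\eps$, and \emph{rigid} otherwise. Its \emph{label} is a uniformly random palette from $Z(u)\cap Z(v)$ if it is flexible, and from $S(u,e)\cap S(v,e)$ if it is rigid. If that intersection is empty, $e$ has no label. These choices are made when they are first needed.

Algorithm~\ref{alg} gives the full procedure. It aborts if some step cannot be carried out. Pieces, groups and the final orientation are chosen deterministically from the input. Thus the \emph{positions} in $\sigma_v$ occupied by each window, and by the reserve, do not depend on the random bits.

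\begin{algorithm}[htb!]
\caption{W-streaming $(\Delta+k)$-edge-coloring}\label{alg}
\begin{algorithmic}[1]
\Statex \underline{\textbf{Initialize}:}
\State Draw the orderings $\sigma_v$, and set the buffer $F\gets\emptyset$.
\Statex \underline{\textbf{Process}(edge $e$):}
\State Add $e$ to $F$.
\While{$F$ has a subgraph of minimum degree greater than $32w$}
\State Find a \emph{piece} $P\subseteq F$ by Lemma~\ref{lem:piece}, remove it from $F$, and call \textbf{ColorPiece}($P$).
\EndWhile
\Statex \underline{\textbf{ColorPiece}($P$):}
\State At each $v\in V(P)$, the edges of $P$ form a group. Call its window $S(v)$, of size $r(v)=d_P(v)/a$.
\State For each palette $p$, let $S_p=\{v:p\in S(v)\}$, and let $T_p$ be the rigid edges of $P$ labeled $p$.
\State Each $v\in V(P)$ becomes a \emph{volunteer} with probability $\delta r(v)$, and then picks $p_v\in S(v)$ uniformly.
\State For each volunteer $v$, let $D_v$ be its rigid edges in $P$ to non-volunteers $u$ with $p_v\in Z_0(u)$. Let $D=\bigcup_vD_v$.
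\For{each palette $p$}
\State Choose a set $W_p$ of volunteers with $p_v=p$ so that $S_p\setminus W_p$ has equally many vertices on the two sides.\label{l:drop}
\State For each $v\in W_p$, mark $v$ and $b$ edges of $D_v$ as \emph{deferred for $p$}.\label{l:defer}
\State Find a $b$-regular subgraph $M_p\subseteq T_p\setminus D$ on $S_p\setminus W_p$. Color it from palette $p$ and print it.\label{l:regular}
\EndFor
\State Store the edges of $P$ that remain uncolored.
\Statex \underline{\textbf{End of Stream}:}
\State Orient $F$ with out-degrees at most $32w$.
\State Each vertex with $i\ge w$ in-edges forms a group, its \emph{star}, from $a\lfloor i/a\rfloor$ of them.
\For{each palette $p$}
\State Let $Z_p=\{v:p\in Z(v)\}$. Let $I_p$ be the vertices deferred for $p$ or having $p$ in the window of their star.
\State Let $R_p$ consist of the edges deferred for $p$, the rigid edges of $F$ labeled $p$, and all flexible edges labeled $p$.
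\State Find $M'_p\subseteq R_p$ with degrees $b$ on $I_p$ and in $[b-500L,\,b-1]$ on $Z_p$. Color it from palette $p$ and print it.\label{l:final}
\EndFor
\State Color and print all remaining edges with fresh colors, using Vizing's theorem.
\end{algorithmic}
\end{algorithm}

The final orientation exists because $F$ has no subgraph of minimum degree above $32w$. A vertex has at most $32w$ loose out-edges and fewer than $w$ loose in-edges, so $o_v\le33w$. Every edge of $F$ is loose at its tail. Consequently \emph{every edge of $R_p$ joins $Z_p$ to $Z_p\cup I_p$}. The sets $R_p$ are pairwise disjoint, and $I_p$ is disjoint from $Z_p$.

\begin{lemma}\label{lem:typical}
Each of the following holds w.h.p., for every piece $P$ and palette $p$.
\begin{enumerate}[label=(\alph*),nosep]
\item If a label is drawn from the intersection of two sets of sizes $r,r'$, that intersection has size in $[1,2rr'/B]$.
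\item If $p$ is in the window of a group, then $b/\theta'\pm O(\sqrt{b\ell})$ edges of the group are rigid and labeled $p$. If $v\in Z_p$, at least $b/20$ edges at $v$ are flexible and labeled $p$.
\item Each $v\in S_p$ has $O(\delta Ba)$ neighbors in $T_p$ that are volunteers. Each $v\in V(P)$ has $O(\delta d_P(v))$ neighbors $u$ in $P$ that are volunteers with $p_u=p$.
\item Each volunteer $v$ has $|D_v|\ge b$ and $|D_v\cap T_p|\le\eps a$.
\item Line~\ref{l:drop} can be carried out.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the size of the intersection is hypergeometric with mean $rr'/B\ge C\ell/16$.

For (b)--(d), fix the vertex $v$ in question, and condition on $\sigma_v$ and on its volunteer choices. Since $G$ is simple, the edges at $v$ now behave independently. By symmetry, a label that exists is uniform on the relevant window or reserve of $v$. By \eqref{eq:p1}, all the stated bounds are much larger than $\ell$, so by the Chernoff bound it suffices to check the means.

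In (b), the means are $(1-\eps)a=b/\theta'$ and $\eps\Delta/|Z(v)|\ge b/9$, up to a factor $1-O(n^{-10})$ for missing labels. In (c), a neighbor $u$ volunteers with probability at most $\delta B$, independently of the labels. It volunteers with $p_u=p$ with probability $\delta r(u)/B\le\delta$. In (d), $\EE|D_v|=(1-o(1))ar(v)r_0/B\ge2b$. No edge of $D_v$ is labeled $p_v$, and the other palettes of $S(v)$ are symmetric. Hence $\EE|D_v\cap T_p|\le\EE|D_v|/(r(v)-1)\le\eps a/2$.

For (e), let $m=|E(P)|/(aB)$. As $|E(P)|\ge w^2$, we have $m\ge a$. On each side of $P$, the number of vertices of $S_p$ is a sum of independent indicators with mean $m$. The two sides therefore differ by $O(\sqrt{m\ell})$. Each side has $\delta m$ volunteers with $p_v=p$ in expectation, and at least $\delta m/2$ w.h.p. This is enough, because $\delta^2m\ge\ell^{10}$.
\end{proof}

Lines~\ref{l:drop} and~\ref{l:defer} thus succeed. The two remaining steps both use Lemma~\ref{lem:sampling}. That lemma says that a function on a random set of vertices extends to the whole graph at a cost controlled by the sampled edges.

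\begin{lemma}\label{lem:regular-step}
For each piece $P$ and palette $p$, Line~\ref{l:regular} succeeds w.h.p.
\end{lemma}

\begin{proof}
Let $Z$ be the set of non-volunteers in $S_p$, and let $T$ be the edges of $T_p$ inside $Z$. By Lemma~\ref{lem:typical}, \eqref{eq:p2} and \eqref{eq:p3}, each volunteer in $S_p\setminus W_p$ has at least
\[
b/\theta'-O(\sqrt{b\ell})-O(\delta Ba)-\eps a\ \ge\ b
\]
edges of $T_p\setminus D$ going to $Z$. Give $b$ of them weight $1$, and give each edge of $T$ weight $\theta'$. For $v\in Z$, let $\beta(v)$ be $b$ minus the resulting load. Parts (b) and (c) of Lemma~\ref{lem:typical} give $\|\beta\|_\infty=o(\eps^2\phi a)$. The vector $\beta$ is balanced, because $S_p\setminus W_p$ has equal sides and its volunteers have load exactly $b$.

Vertices join $Z$ independently, with probabilities $z_v=(r(v)/B)(1-\delta r(v))$. Let $c=1/(4B)$, so that $c\le z_uz_v$. Condition on orderings satisfying Lemma~\ref{lem:typical}(a) and on the volunteers. Each edge $uv$ of $P$ inside $Z$ then joins $T$ independently, with probability at least $(1-\eps)B/(2r(u)r(v))\ge c/(z_uz_v)$. So Lemma~\ref{lem:sampling} applies to $P$.

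Take any $f\in\RR^Z$. Subtracting a multiple of $s$ changes neither $\ip{\beta}{f}$ nor $\cE_T(f)$, so assume that $\|f-\tau s\|_1\ge\|f\|_1$ for all $\tau$. Let $h$ be the extension of $f$ given by Lemma~\ref{lem:sampling}. By Fact~\ref{f:exp},
\[
c\phi w\|f\|_1\le c\,\cE_P(h)\le K\bigl(\cE_T(f)+L\|f\|_1\bigr).
\]
Since $c\phi w\ge\phi\eps a/16\ge2KL$, this gives $\|f\|_1\le32K\cE_T(f)/(\phi\eps a)$. Therefore $\ip{\beta}{f}\le\eps\,\cE_T(f)$.

By Fact~\ref{f:dual} with $\lambda=0$, we can change each weight on $T$ by at most $\eps$ so that all loads on $S_p\setminus W_p$ equal $b$. The weights stay in $[0,1]$ by \eqref{eq:p2}. Fact~\ref{f:int} gives $M_p$, and Fact~\ref{f:col} colors it with $b$ colors.
\end{proof}

We now turn to the end of the stream. Fix a palette $p$. For the analysis only, define a weighting of all of $G$ by
\[
X(e)=\begin{cases}\theta'&\text{if $e$ is rigid and labeled $p$,}\\ \gamma/\eps&\text{if $e$ is flexible and labeled $p$,}\\ 0&\text{otherwise.}\end{cases}
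\]
The parameters are chosen so that the loads of $X$ are close to $b$. The next lemma shows that the errors are small even across sparse cuts. For $h\in\RR^{V}$, let
\[
\|h\|_*=\frac{\eps}{2B}\,\cE_G(h)+\frac{\eps L}{4}\,\|h\|_1 .
\]

\begin{lemma}\label{lem:noise}
W.h.p., $\ip{b\mathbf 1-\partial X}{h}\le O(C^{-1/2})\|h\|_*$ for all $h\in\RR^V$.
\end{lemma}

\begin{proof}
Let $\tilde X(e)$ be $X(e)$ divided by the probability that $e$ has a label, given whether it is rigid or flexible. This probability is $1-O(n^{-10})$, and it is unchanged by conditioning on the ordering at one endpoint. Replacing $X$ by $\tilde X$ changes each load by $O(n^{-9})$, which the $\|h\|_1$ term absorbs. So it suffices to consider $\beta=b\mathbf 1-\partial\tilde X$. We have $0\le\tilde X(e)\le1$, and for $e\ni v$,
\[
\EE[\tilde X(e)\mid\sigma_v]=\theta\,\frac{\mathbf 1[p\in S(v,e)]}{|S(v,e)|}+\gamma\,\frac{\mathbf 1[p\in Z(v)]}{|Z(v)|}\ =:\ b\,\nu_v(e).
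\]
Sum this over $e\ni v$. If $p$ is in a window of $v$, the sum is $\theta a=b$. If $p\in Z(v)$, it is also $b$, by \eqref{eq:reserve}. So $\nu_v$ is always a probability vector on the edges at $v$, and $\EE\,\nu_v(e)=(\theta+\gamma)/(Bb)=1/\Delta$. Given $\sigma_v$, the values $\tilde X(e)$ at $v$ are independent, so w.h.p.\ $|\beta(v)|=O(\sqrt{b\ell})$.

\emph{The potential.} Let $A$ be the adjacency matrix of $G$ divided by $\Delta$. Set $\mu=B/\Delta$ and $Q=(1+\mu)I+A$. Then
\begin{equation}\label{eq:form}
f^{\top}Qh=\frac1\Delta\sum_e\nabla f(e)\nabla h(e)+\mu\ip{f}{h}.
\end{equation}
In particular $Q\succeq\mu I$. The Neumann series shows that $\|Q^{-1}f\|_\infty\le\|f\|_\infty/\mu$. Let $\psi=Q^{-1}\beta$. We claim that
\begin{equation}\label{eq:psi}
\|\psi\|_\infty=O(\eps b/\sqrt C)\quad\text{w.h.p.}
\end{equation}
This implies the lemma. Indeed, \eqref{eq:form} gives $\ip{\beta}{h}=\psi^\top Qh\le\|\psi\|_\infty\bigl(\frac2\Delta\cE_G(h)+\mu\|h\|_1\bigr)$, and we have $b/\Delta\le1/B$ and $b\mu\le1$.

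Fix a vertex $x$ with indicator vector $\mathbf 1_x$, and let $t=Q^{-1}A\mathbf 1_x$. This vector does not depend on the random bits, and $(1+\mu)\psi(x)=\beta(x)-\ip{\beta}{t}$. Since $G$ is simple, $\|A\mathbf 1_x\|_\infty=\|A\mathbf 1_x\|_2^2=1/\Delta$. Therefore
\begin{equation}\label{eq:t}
\|t\|_\infty\le\frac1B,\qquad \sum_e\nabla t(e)^2\le\Delta\,t^\top Qt\le\frac{\Delta}{B}.
\end{equation}
Decompose $-\ip{\beta}{t}=\sum_e(\tilde X(e)-b/\Delta)\nabla t(e)$ as $\sum_vU_v+\sum_e\xi_e\nabla t(e)$, where
\[
U_v=b\sum_{e\ni v}\Bigl(\nu_v(e)-\frac1\Delta\Bigr)\nabla t(e),\qquad \xi_{uv}=\tilde X(uv)-b\nu_u(uv)-b\nu_v(uv)+\frac b\Delta .
\]

\emph{Vertex terms.} The $U_v$ are independent with mean zero, and $|U_v|\le4b/B$. By Jensen's inequality, $\EE U_v^2\le(b^2/\Delta)\sum_{e\ni v}\nabla t(e)^2$. The total variance is thus at most $2b^2/B$ by \eqref{eq:t}. Bernstein's inequality gives, w.h.p.,
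\[
\Bigl|\sum_vU_v\Bigr|=O\bigl(b\sqrt{\ell/B}+b\ell/B\bigr)=O(\eps b/\sqrt C).
\]

\emph{Edge terms.} We have $|\xi_{uv}|\le2$ and $\EE[\xi_{uv}\mid\sigma_u]=\EE[\xi_{uv}\mid\sigma_v]=0$. Order the vertices, and let $\eta_v$ be the sum of $\xi_{uv}\nabla t(uv)$ over the earlier neighbors $u$ of $v$. Expose each $\sigma_v$ in turn, together with the choices on the edges from $v$ to earlier vertices. Then the $\eta_v$ are martingale differences. Also, given $\sigma_v$, the summands of $\eta_v$ are independent with mean zero.

Rio's inequality \cite{Rio} states that martingale differences $Y_i$ satisfy $\|\sum Y_i\|_q^2\le(q-1)\sum\|Y_i\|_q^2$ for $q\ge2$. Applying it twice and using \eqref{eq:t} gives $\|\sum_v\eta_v\|_q\le2q\sqrt{\Delta/B}$. Take $q=10\ell$. By Markov's inequality, w.h.p.\ $|\sum_v\eta_v|=O(\ell\sqrt b)=o(\eps b)$. Together with $|\beta(x)|=o(\eps b)$, this proves \eqref{eq:psi}.
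\end{proof}

\begin{lemma}\label{lem:final-step}
For each palette $p$, Line~\ref{l:final} succeeds w.h.p.
\end{lemma}

\begin{proof}
\emph{Accounting for the earlier decisions.} Change $X$ into a weighting $Y$ as follows.
\begin{itemize}[nosep]
\item A rigid edge of a piece gets weight $1$ if it lies in that piece's $M_p$ or is deferred for $p$. Otherwise it gets weight $0$.
\item If $p$ is in the window of a star, the rigid edges of that star labeled $p$ get equal weights summing to $b$. By Lemma~\ref{lem:typical}(b), each of these weights changes by $O(\sqrt{\ell/b})$, and so stays below $1$.
\end{itemize}
Every vertex outside $Z_p$ now has load exactly $b$. So $\beta=b\mathbf 1-\partial Y$ is supported on $Z_p$.

Let $c=\eps/(2B)$. For a piece $P$, let $\beta_P$ be the load vector of $X-Y$ restricted to $P$; it is balanced. If $v\in S_p$, then $|\beta_P(v)|=O(\sqrt{b\ell})$ by Lemma~\ref{lem:typical}(b). If $v\notin S_p$, only deferred edges contribute, and $|\beta_P(v)|=O(\delta d_P(v))$ by Lemma~\ref{lem:typical}(c). Since $c\,d_P(v)\ge cw\ge\eps^2a/8$, both bounds are $o(c\phi\,d_P(v))$ by \eqref{eq:p3}. Fact~\ref{f:exp} gives $\ip{\beta_P}{h}\le o(c)\,\cE_P(h)$ for all $h$.

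On each edge of $F$ we have $|X(e)-Y(e)|=o(c)$, again by \eqref{eq:p3}. The pieces and $F$ partition $E(G)$. Adding these bounds to Lemma~\ref{lem:noise} yields
\begin{equation}\label{eq:base}
\ip{\beta}{h}\le O(C^{-1/2})\|h\|_*\qquad\text{for all }h\in\RR^V .
\end{equation}

\emph{Routing through the reserve.} Let $H$ be the set of flexible edges labeled $p$. Vertices join $Z_p$ independently, with probabilities $z_v=|Z(v)|/B\ge\eps/4$, and $c\le z_uz_v$. Given orderings satisfying Lemma~\ref{lem:typical}(a), each edge $uv$ inside $Z_p$ joins $H$ independently, with probability $\eps/|Z(u)\cap Z(v)|\ge c/(z_uz_v)$. By Lemma~\ref{lem:sampling}, each $f\in\RR^{Z_p}$ has an extension $h$ with $\|h\|_*\le K(\cE_H(f)+L\|f\|_1)$. Since $\beta$ is supported on $Z_p$, \eqref{eq:base} gives, for large enough $C$,
\[
\ip{\beta}{f}=\ip{\beta}{h}\le\tfrac15\cE_H(f)+L\|f\|_1 .
\]
By Fact~\ref{f:dual}, we can change each weight on $H$ by at most $1/5$ so that all loads on $Z_p$ lie in $[b-L,b+L]$. These weights were $\gamma/\eps=1/2+o(1)$, so they now lie in $[1/5,4/5]$.

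By Lemma~\ref{lem:typical}(b), $H$ contributes between $b/100$ and $2b$ to each load on $Z_p$. Multiply the weights on $H$ by $1-200L/b$. We obtain a $[0,1]$-weighting of $R_p$ with loads exactly $b$ on $I_p$ and in $[b-401L,\,b-L]$ on $Z_p$.

\emph{Rounding.} The set $I_p$ is independent in $R_p$. Orient $R_p$ so that all edges at $I_p$ point into $I_p$. Split each vertex into a copy holding its in-edges and a copy holding its out-edges, and apply Fact~\ref{f:int} to the resulting bipartite graph. Vertices of $I_p$ get degree exactly $b$. Each vertex of $Z_p$ gets a degree within $2$ of its load. This gives $M'_p$. Its vertices of degree $b$ form an independent set, so $b$ colors suffice by Fact~\ref{f:col}.
\end{proof}

\begin{theorem}[Formal version of Theorem~\ref{thm:ub}]\label{thm:ub-formal}
Let $n$ be sufficiently large and $\log^6n\le k\le\Delta^{1/10}$. There is a polynomial-time one-pass W-streaming algorithm that uses $O(n\Delta\log^3n/k)$ bits and, on every simple graph and every edge order, produces a proper $(\Delta+k)$-edge-coloring with probability at least $1-n^{-5}$.
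\end{theorem}

For $k<\log^6n$, Theorem~\ref{thm:ub} follows by storing the whole graph.

\begin{proof}
Apply Lemma~\ref{lem:regular} and run Algorithm~\ref{alg}. By Lemmas~\ref{lem:typical}, \ref{lem:regular-step} and \ref{lem:final-step}, it aborts with probability $O(n^{-6})$.

\emph{Colors.} Fix a vertex $v$ and a palette $p$. The windows and the reserve of $v$ partition the palettes. So all edges at $v$ colored from $p$ lie in a single graph, either one piece's $M_p$ or $M'_p$. Hence the coloring is proper. There are exactly $b$ such edges if $p\notin Z(v)$, and at least $b-500L$ otherwise. By \eqref{eq:reserve}, the edges left for the last line have maximum degree at most $\Delta-Bb+4500L\eps B$. The number of colors is therefore at most
\[
\Delta+4500L\eps B+1=\Delta+O(k/C)\le\Delta+k .
\]

\emph{Space.} The buffer holds at most $32wn+1=O(\eps n\Delta)$ edges. The number of edges printed from a piece $P$ is
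\[
\frac b2\sum_p|S_p\setminus W_p|\ \ge\ \frac b2\sum_{v\in V(P)}(r(v)-1)\ \ge\ \theta(1-1/r_0)|E(P)|\ \ge\ (1-5\eps)|E(P)| .
\]
So the pieces leave $O(\eps n\Delta)$ stored edges in total. The orderings have $nB\le\eps n\Delta$ entries. Each stored item takes $O(\log n)$ bits, for a total of $O(n\Delta\log^3n/k)$. Section~\ref{sec:impl} covers running time and scratch space.
\end{proof}

\section{Lower bounds for edge coloring near Vizing's bound}

Let $\Delta$ be even. A \emph{gadget} is a bipartite graph on at most $4\Delta$ vertices, built in two parts.

For the first part, take $K_{\Delta,\Delta/2}$ and replace each vertex by two copies. Replace each edge by one of the two perfect matchings between the copies of its endpoints, chosen independently at random. This gives a set $U$ of $2\Delta$ vertices of degree $\Delta/2$, and a set $Y$ of $\Delta$ vertices of degree $\Delta$.

The second part is determined by a set $J\subseteq U$ with $|J|\le\Delta$. Take a set $Y'$ of $\lceil|U\setminus J|/2\rceil\ge\Delta/2$ new vertices. Join each vertex of $U\setminus J$ to $\Delta/2$ of them, going through $Y'$ cyclically. All degrees are now at most $\Delta$. Outside $J$, they fall short of $\Delta$ by at most $\Delta/2$ in total.

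\begin{lemma}\label{lem:gadget}
Take a proper coloring of a gadget with $\Delta+k$ colors, where $1\le k\le\Delta$. Let $\chi_c(u)=1$ if color $c$ appears at $u$, and $\chi_c(u)=-1$ otherwise. Then $\sum_c\bigl|\sum_{u\in J}\chi_c(u)\bigr|\le11k\Delta$.
\end{lemma}

\begin{proof}
Suppose $c$ appears at $x_c$ vertices of $J$ and is missing at $m_c$ vertices outside $J$. It appears at equally many vertices of $U$ and of $Y\cup Y'$. So $\bigl|(2\Delta-|J|)+x_c-\Delta-|Y'|\bigr|\le m_c$, which gives $\bigl|2x_c-|J|\bigr|\le2m_c+1$. Sum over the $\Delta+k$ colors, using $\sum_cm_c\le4k\Delta+\Delta/2$.
\end{proof}

\begin{theorem}[Formal version of Theorem~\ref{thm:lb}]\label{thm:lb-formal}
Let $n\ge4\Delta$ and $1\le k\le\sqrt\Delta/1500$. A one-pass W-streaming algorithm that $(\Delta+k)$-edge-colors every bipartite graph of maximum degree at most $\Delta$ with probability at least $2/3$ uses $\Omega(n\Delta/k)$ bits. This holds even if it has a free random oracle.
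\end{theorem}

\begin{proof}
If $\Delta$ is odd, replace $(\Delta,k)$ by $(\Delta-1,k+1)$. We may thus assume that $\Delta$ is even and $k\le\sqrt\Delta/700$. Set $j=(440k)^2$ and $\rho=j/\Delta\le1/2$.

Take $g=\lfloor n/(4\Delta)\rfloor$ independent gadgets. In each, fix $\Delta$ vertices of $U$ and put each of them in $J$ independently with probability $\rho$. Stream all the first parts, followed by all the second parts. By averaging, we may assume that the algorithm is deterministic, uses $S$ bits, and succeeds with probability at least $2/3$ on this distribution.

Let $H$ be the set of first-part edges that are still unprinted when the second parts begin. Fix the sets $J$. The memory state at that moment determines which $U$--$Y$ pairs are printed later, and on a successful run these pairs form $H$. Any fixed set of $m$ pairs lies in the first parts with probability at most $2^{-m/2}$. By a union bound over states, the run succeeds with $|H|>2S+20$ with probability at most $2^{-9}$. So the event $\mathcal G$ that the run succeeds and $|H|\le2S+20$ has probability at least $0.66$.

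Define $\chi'_c(u)$ like $\chi_c(u)$, but using only the colors printed before the second parts begin. Both $\chi'$ and $H$ are independent of the sets $J$. Fix the first parts, a gadget and a color. Then $\sum_{u\in J}\chi'_c(u)$ is a sum of independent terms bounded by $1$, with variance at least $j/2$. By the Berry--Esseen theorem, its absolute value is at most $\sqrt j/10$ with probability at most $0.15$. It follows that
\[
\EE\Bigl[\mathbf 1_{\mathcal G}\Bigl|\sum_{u\in J}\chi'_c(u)\Bigr|\Bigr]\ge\frac{\sqrt j}{20}=22k .
\]

Each edge of $H$ changes at most one value $\chi'_c(u)$ with $u\in U$, and this $u$ lies in $J$ with probability at most $\rho$. Sum over gadgets and colors, and apply Lemma~\ref{lem:gadget}:
\[
22gk\Delta\le11gk\Delta+2\rho(2S+20).
\]
Hence $S=\Omega(gk\Delta/\rho)=\Omega(n\Delta/k)$.
\end{proof}

\section{Supporting lemmas}

We use Cheeger's inequality in its algorithmic form \cite{Chung}. Given a connected graph and $\phi_0>0$, a sweep over an approximate second eigenvector does one of two things. It either finds a cut with at most $\phi_0$ times as many edges as the volume of its smaller side, or certifies that the graph is a $(\phi_0^2/8)$-expander.

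\begin{lemma}\label{lem:piece}
There is a $\phi=\Theta(1/\log^2n)$ with the following property. Let $a$ and $r_0\ge\phi^{-2}$ be positive integers, and let $w=r_0a$. In any simple graph on at most $n$ vertices with minimum degree greater than $32w$, one can deterministically find a bipartite $\phi$-expander whose degrees are multiples of $a$ and at least $w$.
\end{lemma}

\begin{proof}
Let $\phi_0=1/(8\log n)$ and $\phi=\phi_0^2/16$. If the graph has $n'$ vertices, take a bipartite subgraph with $m>8wn'$ edges. Repeatedly delete vertices of degree below $2w$, and the edges of cuts found by the sweep in a component.

The vertex deletions remove fewer than $m/4$ edges. Charge each cut to the edge endpoints on its side of smaller volume, at most $\phi_0$ to each. Whenever an endpoint is charged, the volume of its component at least halves. So the cuts remove at most $2m\phi_0\log(2m)\le m/2$ edges. Some component $P_0$ survives, and it is a $2\phi$-expander with degrees $d(v)\ge2w$.

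Round each $(1-\phi/2)d(v)$ up or down to a multiple $d'(v)$ of $a$, so that the two sides have equal sums. This is possible because the unrounded sums are equal. The vector of rounding errors is balanced, and its entries are at most $a\le(\phi/2)(2\phi)d(v)$ in absolute value. By Facts~\ref{f:exp} and~\ref{f:dual}, $d'$ is the load vector of a weighting of $P_0$ with values in $[1-\phi,1]$. Fact~\ref{f:int} gives a subgraph with degrees $d'$. Each vertex loses at most a $\phi$ fraction of its edges, so this subgraph is a $\phi$-expander with degrees at least $w$.
\end{proof}

In the next two lemmas, $L=\lceil200\log n\rceil$.

\begin{lemma}\label{lem:matrix}
Let $M_i\succeq0$ and $\Lambda\succ0$ be matrices of dimension at most $n$, and suppose $M_i\preceq(2q_i/L)\Lambda$ with $q_i\in(0,1]$. Put each $i$ in a set $J$ independently, with probability at least $q_i$. Then w.h.p.\ $\sum_iM_i\preceq2\sum_{i\in J}M_i/q_i+\Lambda$.
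\end{lemma}

\begin{proof}
We use the matrix Chernoff bound \cite{Tropp}. If independent positive semidefinite matrices of dimension at most $n$ have norm at most $R$, and their expected sum is $\succeq I$, then their sum is $\succeq I/2$ except with probability $ne^{-1/(8R)}$. Apply this with $R=2/L$ to the matrices $\mathbf 1[i\in J]M_i/q_i$ and $L$ copies of $\Lambda/L$, all conjugated by $(\sum_iM_i+\Lambda)^{-1/2}$.
\end{proof}

\begin{lemma}[Sampling vertices and edges]\label{lem:sampling}
There is an absolute constant $K$ with the following property. Let $\Gamma=(V,E)$ be a simple graph on at most $n$ vertices. Let $c>0$ and $z_v\in(0,1]$ satisfy $c\le z_uz_v$ for all $uv\in E$. Put each $v$ in $Z$ independently with probability $z_v$. Then put each edge $uv$ inside $Z$ in $T$ independently with probability $c/(z_uz_v)$. W.h.p., every $f\in\RR^Z$ has an extension $h\in\RR^V$ with
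\[
c\,\cE_E(h)+L\sum_vz_v|h(v)|\le K\bigl(\cE_T(f)+L\|f\|_1\bigr).
\]
\end{lemma}

The conclusion persists if $T$ is enlarged. So the lemma also applies when the edge probabilities are larger than stated.

\begin{proof}
Write $f=\int_0^\infty f_t\,dt$, where $f_t=\mathrm{sign}(f)\mathbf 1[|f|>t]$. The right-hand side is additive under this decomposition, and the left-hand side is subadditive. So it suffices to treat $f$ with values in $\{0,\pm1\}$. Define
\[
\Phi=\sum_{uv\in E,\ u,v\in Z}\frac{c}{z_uz_v}\nabla f(uv)^2+L\|f\|_2^2 .
\]
Apply Lemma~\ref{lem:matrix} to the edges inside $Z$, with $\Lambda=LI$. This gives $\Phi\le2\sum_{e\in T}\nabla f(e)^2+2L\|f\|_2^2\le4(\cE_T(f)+L\|f\|_1)$. It remains to find an extension of cost $O(\Phi)$. We undo the vertex sampling at one endpoint of each edge, and then at the other.

\emph{First endpoint.} For $v\in V$ and $U\subseteq Z$, define the positive semidefinite quadratic form
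\[
Q_v^U(f)=\min_{t\in\RR}\Bigl(\sum_{u\in N(v)\cap U}\frac c{z_u}(f(u)+t)^2+Lz_vt^2\Bigr).
\]
Taking $t=0$ shows that $Q_v^U(f)\le z_v\|f\|_2^2$. Split $Z$ uniformly at random into three parts $Z^1,Z^2,Z^3$, and let $U_i=Z\setminus Z^i$. Given $U_i$, each $v\notin U_i$ lies in $Z^i$ independently with probability at least $z_v/3$. Lemma~\ref{lem:matrix} with $\Lambda=2LI$ gives
\[
\sum_{v\notin U_i}Q_v^{U_i}(f)\le6\sum_{v\in Z^i}\frac{Q_v^{U_i}(f)}{z_v}+2L\|f\|_2^2\le8\Phi,
\]
where the last step takes $t=f(v)$.

We claim that $Q_v^Z\le\sum_iQ_v^{U_i}$. Use the identity
\[
\min_t\sum_j\omega_j(x_j+t)^2=\frac{\sum_{j<j'}\omega_j\omega_{j'}(x_j-x_{j'})^2}{\sum_j\omega_j},
\]
treating $Lz_vt^2$ as a term with $x_j=0$. Every pair of terms of $Q_v^Z$ also appears in some $Q_v^{U_i}$, whose denominator is no larger. This proves the claim, and so $\sum_{v\notin Z}Q_v^Z(f)\le24\Phi$.

Let $g=f$ on $Z$. For $v\notin Z$, let $g(v)$ be an integer nearest to the minimizer in $Q_v^Z(f)$. Because $f$ is integer-valued, this rounding multiplies each squared term by at most $4$. Hence
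\begin{equation}\label{eq:half}
\sum_{u\in Z}\sum_{v\in N(u)}\frac c{z_u}(f(u)+g(v))^2+L\sum_{v\in V}z_vg(v)^2=O(\Phi).
\end{equation}
Here the terms with $v\in Z$ are bounded directly by $2\Phi$.

\emph{Second endpoint.} For $u\in V$, define a form on $\RR^V$ by
\[
Q'_u(g)=\min_{t\in\RR}\Bigl(c\sum_{v\in N(u)}(g(v)+t)^2+Lz_ut^2\Bigr)\ \le\ z_u\sum_vz_vg(v)^2 .
\]
These forms do not depend on $Z$. Lemma~\ref{lem:matrix} with $\Lambda=L\,\mathrm{diag}(z_v)$ gives, for all $g$ simultaneously,
\[
\sum_{u\in V}Q'_u(g)\le2\sum_{u\in Z}\frac{Q'_u(g)}{z_u}+L\sum_vz_vg(v)^2 .
\]
For our $g$, the right-hand side is $O(\Phi)$: take $t=f(u)$ and use \eqref{eq:half}.

Let $g'=f$ on $Z$. For $u\notin Z$, let $g'(u)$ be an integer nearest to the minimizer in $Q'_u(g)$. Using \eqref{eq:half} for the terms with $u\in Z$, we get
\begin{equation}\label{eq:full}
c\sum_{u\in V}\sum_{v\in N(u)}(g'(u)+g(v))^2+L\sum_uz_ug'(u)^2=O(\Phi).
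\end{equation}
Finally, $h=(g+g')/2$ extends $f$, and $2|\nabla h(uv)|\le|g'(u)+g(v)|+|g'(v)+g(u)|$. Every integer $x$ satisfies $|x|\le x^2$, so \eqref{eq:half} and \eqref{eq:full} give the required bound.
\end{proof}

\section{Regarding implementation}\label{sec:impl}

The weightings $X$ and $Y$ and the potential $\psi$ appear only in the analysis. Line~\ref{l:regular} and the degree rounding in Lemma~\ref{lem:piece} are bipartite flow problems.

For Line~\ref{l:final}, it is enough to find any $[0,1]$-weighting of $R_p$ with loads $b$ on $I_p$ and in $[b-401L,b-L]$ on $Z_p$. Solve this as an integral flow problem on the bipartite double cover of $R_p$, and average the two copies of each edge. Then round as in Lemma~\ref{lem:final-step}.

The colorings of Fact~\ref{f:col} are found by the usual alternating-path and fan algorithms. All these routines take polynomial time and $O(1)$ words per stored edge and vertex. The eigenvector for Lemma~\ref{lem:piece} can be approximated deterministically by power iteration from each coordinate vector. This needs $O(n\log^4n)$ further bits, which is within the space bound because $\Delta/k\ge k^9$.

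We have not optimized the exponent $1/10$. It comes from requiring the errors within a single piece to be small enough for one round of repair. We conjecture that $\tO(n\Delta/k)$ bits suffice for all $k\le\sqrt\Delta$. A proof would seem to need unused palettes to be recycled during the stream.

\end{document}
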